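\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Y}{\mathrm{Y}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GK}{GKdim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Primitive ideals of Yangians]{Primitive ideals of Yangians, finite $W$-algebras and tensor products beyond highest weight modules}
\author{Claude}
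\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible module over the Yangian of a simple Lie algebra is either faithful or has polynomial $R$-matrices with all finite dimensional irreducible modules. No weight condition is imposed. For $\gl_n$ this means that every irreducible module whose annihilator is not centrally generated is, up to a twist, a module over a finite $W$-algebra. We deduce a description of all primitive ideals of the Yangian of $\gl_n$ and an analogue of Duflo's theorem. We also give a necessary and sufficient condition for the irreducibility of the tensor product of real finite dimensional modules with an arbitrary non-faithful irreducible module.
\end{abstract}

\maketitle

\section{Introduction}

Yangians were defined by Drinfeld \cite{D1} in connection with rational solutions of the Yang--Baxter equation. The Yangian $\Y(n)$ of $\gl_n$ is generated by the coefficients of an $n\times n$ matrix $T(u)$ of power series in $u^{-1}$. Requiring $T(u)$ to have degree at most $p$ in $u^{-1}$ gives Cherednik's Yangian of level $p$ \cite{C}. Ragoucy and Sorba \cite{RS} and Brundan and Kleshchev \cite{BK1} identified this quotient with the finite $W$-algebra $W(\pi)$ of the pyramid $\pi=(p^n)$, which has $n$ rows of length $p$.

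Finite $W$-algebras supply many infinite dimensional $\Y(n)$-modules. Their highest weight modules were studied in \cite{BK2} and their Gelfand--Tsetlin modules in \cite{KTWWY}. Futorny, Ramirez and Zhang \cite{FRZ} constructed a large explicit family, the relation modules. They also gave sufficient conditions for a tensor product of highest weight relation modules to be irreducible, extending one direction of Molev's criterion \cite{M1}.

This leads to two general questions. Which irreducible modules of the Yangian come from finite $W$-algebras? Is there an exact irreducibility criterion for tensor products when a factor has no highest weight? We answer the first question, and we answer the second when that factor is non-faithful and the others are finite dimensional and real. We obtain:\\

\noindent - Polynomiality of $R$-matrices for every non-faithful irreducible module, in all Lie types (Theorem \ref{thm-A});\\
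- A description of the primitive spectrum of $\Y(n)$ (Theorem \ref{thm-B});\\
- An irreducibility criterion for tensor products (Theorem \ref{thm-C}, Corollary \ref{cor-binary}).\\

Let $\g$ be a simple Lie algebra. For $\Y(\g)$-modules $E$ and $V$ with $\dim E<\infty$, let $T_{E,V}(u)$ be the action of the universal $R$-matrix on $E\otimes V$. It is a power series in $u^{-1}$. We call it \emph{polynomial up to a scalar} if $g(u)T_{E,V}(u)$ is a polynomial in $u$ for some nonzero $g\in\C((u^{-1}))$.

\begin{theorem}\label{thm-A}
Let $V$ be any irreducible $\Y(\g)$-module and let $A=\Y(\g)/\Ann V$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $\Ann V\neq 0$;
\item[(ii)] $T_{E,V}(u)$ and its inverse are polynomial up to a scalar for every finite dimensional irreducible module $E$;
\item[(iii)] $T_{E,V}(u)$ is polynomial up to a scalar for one nontrivial such $E$;
\item[(iv)] $A$ is noetherian;
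\item[(v)] $A$ has finite Gelfand--Kirillov dimension.
\end{itemize}
\end{theorem}

A \emph{twist} of $\Y(n)$ is an automorphism $T(u)\mapsto f(u)T(u)$ with $f\in 1+u^{-1}\C[[u^{-1}]]$.

\begin{theorem}\label{thm-B}
Let $n\geq 2$.
\begin{itemize}
\item[(i)] If the annihilator of an irreducible $\Y(n)$-module is not generated by central elements, then a twist of this module factors through $W(p^n)$ for some $p$.
\item[(ii)] The primitive ideals of $\Y(n)$ are the ideals generated by maximal ideals of the center, and the twists of the preimages of primitive ideals of the algebras $W(p^n)$.
\item[(iii)] Every primitive ideal of $\Y(n)$ is the annihilator of an irreducible highest weight module.
\end{itemize}
\end{theorem}

The primitive ideals of $W(p^n)$ are parametrized by Young tableaux, by results of Losev and Joseph recalled in Section \ref{sec-prim}. Part (iii), which uses those results, is the analogue of Duflo's theorem \cite{Du}.

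A finite dimensional module $E$ is \emph{real} if $E\otimes E$ is irreducible. Finite dimensional irreducible evaluation modules of $\Y(n)$ are real \cite{M1}. Write $E_a$ for the shift of $E$ by $a\in\C$.

\begin{theorem}\label{thm-C}
Let $V$ be a non-faithful irreducible $\Y(\g)$-module and let $E$ be real. Then $E_a\otimes V$ has an irreducible socle for every $a$. It is irreducible if and only if $d_{E,V}(a)\neq 0$, where $d_{E,V}$ is the monic polynomial defined in \eqref{eq-d}. This polynomial depends only on $E$ and $\Ann V$.
\end{theorem}

The theorem applies to every irreducible $W(p^n)$-module, and in particular to all irreducible relation modules over these algebras.

For finite dimensional $V$, rationality of the $R$-matrix up to a scalar is due to Drinfeld \cite{D1}. Hernandez and Zhang \cite{HZ} obtained polynomial $R$-matrices and truncation for irreducible modules in the category $\mathcal O$ of a shifted Yangian. Recent work on tensor products, such as \cite{KLLPW} and \cite{FLZ}, also concerns category $\mathcal O$ or finite dimensional modules. In our setting there need not be any weight vector. We work instead with the variety which $\Ann V$ cuts out in the spectrum of the Gelfand--Tsetlin subalgebra.

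Three ingredients are adapted from earlier work. The growth estimate in Proposition \ref{prop-growth} is the Yangian version of a theorem of Biswal and Sierra \cite{BS} on current algebras. The last step of Proposition \ref{prop-main} is an argument of Martindale \cite{Ma}. Once polynomiality is known, Theorem \ref{thm-C} follows by the method of Kang, Kashiwara, Kim and Oh \cite{KKKO}.

We do not construct explicit bases, and we do not treat non-rectangular pyramids or products of two infinite dimensional modules. Duflo's theorem is proved in type $A$ only.

\section{Yangians and finite $W$-algebras}

We work over $\C$. A subscript $k$ denotes extension of scalars to a field $k\supset\C$, and $K=\C(u)\subset\C((u^{-1}))$. Fix an invariant form on $\g$ with Casimir tensor $\Omega$, and simple roots $\alpha_i$. Put $b_{ij}=(\alpha_i,\alpha_j)/2$.

\subsection{The Yangian}
The Yangian $\Y=\Y(\g)$ \cite{D1} is a Hopf algebra with bijective antipode. It is generated by primitive elements $x\in\g$ and by elements $J(x)$ with
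$$\Delta J(x)=J(x)\otimes 1+1\otimes J(x)+\tfrac12[x\otimes 1,\Omega].$$
The shifts $\tau_a:x\mapsto x$, $J(x)\mapsto J(x)+ax$ are Hopf automorphisms. Let $\Y^{\leq m}$ be the filtration with $\deg x=1$ and $\deg J(x)=2$. Then
\begin{equation}\label{eq-conn}
\Delta(y),\ \Delta^{\rm op}(y)\in 1\otimes y+\Y\otimes\Y^{\leq m-1}\qquad(y\in\Y^{\leq m}).
\end{equation}
The adjoint action of $\g$ integrates to the simply connected group $G$. This group acts by Hopf automorphisms which commute with the shifts and preserve all two-sided ideals of $\Y_k$. We write $\Y_\beta$ for the weight spaces.

We also use the generators $x^\pm_{i,r}$, $\xi_{i,r}$ ($r\geq0$) of \cite{D2}. The $\xi_{i,r}$ freely generate a commutative subalgebra $\Gamma$, which we call the \emph{Gelfand--Tsetlin subalgebra}. Put $\xi_i(z)=1+\sum_r\xi_{i,r}z^{-r-1}$, so that $\tau_a\xi_i(z)=\xi_i(z-a)$. Let $\sigma$ be the operator $x^\pm_{i,r}\mapsto x^\pm_{i,r+1}$. The defining relations give
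\begin{gather}
[x^+_{i,r},x^-_{i,s}]=\xi_{i,r+s},\label{eq-ef}\\
\xi_j(z)\,x^\pm_{i,r}\,\xi_j(z)^{-1}=\Big(\frac{z-\sigma+b_{ij}}{z-\sigma-b_{ij}}\Big)^{\pm1}x^\pm_{i,r},\label{eq-he}
\end{gather}
where we expand in $z^{-1}$. By \cite{Kn},
\begin{equation}\label{eq-tri}
\Delta\xi_i(z)-\xi_i(z)\otimes\xi_i(z)\in\Big(\bigoplus_{\beta>0}\Y_{-\beta}\otimes\Y_\beta\Big)[[z^{-1}]].
\end{equation}

We need the Poincar\'e--Birkhoff--Witt theorem for the two standard filtrations of $\Y$ \cite{Le}, \cite{KWWY}, \cite{FKPRW}. There are elements $x_{(r)}$, $r\geq 0$, linear in $x\in\g$ and including the $\xi_{i,r}$. As $x$ runs over a basis of $\g$, the ordered monomials in them form a basis of $\Y$. Moreover, $[x_{(r)},y_{(s)}]-[x,y]_{(r+s)}$ is a combination of monomials $x^1_{(r_1)}\cdots x^l_{(r_l)}$ with
\begin{equation}\label{eq-pbw}
\textstyle\sum_j r_j\leq r+s-1\quad\text{and}\quad\sum_j(r_j+1)\leq r+s+1.
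\end{equation}
In particular $\Y$ is free over $\Gamma$. So $\Y$ is not noetherian and $\GK\Y=\infty$.

The next statement is proved in Section \ref{sec-proofs}.

\begin{proposition}\label{prop-growth}
If $I$ is a nonzero ideal of $\Y$, then $\GK\Y/I<\infty$.
\end{proposition}

\subsection{$R$-matrices}
There is a series $\R(u)\in1+u^{-1}(\Y\otimes\Y)[[u^{-1}]]$ which satisfies the Yang--Baxter equation and
\begin{gather}
(\tau_u\otimes1)\Delta(y)\cdot\R(u)=\R(u)\cdot(\tau_u\otimes1)\Delta^{\rm op}(y),\notag\\
(1\otimes\Delta)\R(u)=\R_{12}(u)\R_{13}(u),\qquad(1\otimes\tau_a)\R(u)=\R(u-a).\label{eq-cab}
\end{gather}
See \cite{D1}, \cite{GTLW}; our series is the inverse of the one in \cite{GTLW}.

Let $(E,\rho)$ be a finite dimensional module. Put
$$T_E(u)=(\rho\otimes1)\R(u),\qquad\Delta_u=(\rho\tau_u\otimes1)\Delta,\qquad\Delta'_u=(\rho\tau_u\otimes1)\Delta^{\rm op}.$$
The maps $\Delta_u$ and $\Delta'_u$ take values in $\End E\otimes\Y[u]$, and
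\begin{equation}\label{eq-int}
\Delta_u(y)T_E(u)=T_E(u)\Delta'_u(y).
\end{equation}
Let $E_a$ be $E$ with the action $\rho\tau_a$, and define the $\Y_K$-module $E_u$ likewise. For a $\Y_K$-module $M$ we identify $E_u\otimes M$ and $M\otimes E_u$ with the space $E\otimes_\C M$, on which $y$ acts by $\Delta_u(y)$ and $\Delta_u'(y)$ respectively.

Denote the entries of $T_E(u)$ and $T_E(u)^{-1}$ by $t_{ab}(u)$ and $\tilde t_{ab}(u)$. If $E$ is irreducible and nontrivial, the coefficients of the $t_{ab}(u)$ generate $\Y$ \cite{D1}, \cite{W}.

\begin{lemma}\label{lem-bimod}
We have $\sum_{a,b}\Y[u]\,t_{ab}(u)=\sum_{a,b}t_{ab}(u)\,\Y[u]$. The same holds for the $\tilde t_{ab}(u)$.
\end{lemma}

\begin{proof}
Replace $\Y$ by $\Y^{\leq m}$ and use induction on $m$, with \eqref{eq-conn} and \eqref{eq-int}.
\end{proof}

\begin{lemma}\label{lem-noeth}
Let $B$ be a quotient of $\Y_k$ and let $E$ be irreducible and nontrivial. Suppose that $g(z)T_E(z)$ becomes a polynomial over $B$ for some nonzero $g\in k((z^{-1}))$. Then $B$ is noetherian and $\GK B<\infty$.
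\end{lemma}

\begin{proof}
Dividing by the leading term of $g$, we get a scalar multiple $T(z)=1+\sum_{r=1}^pT^{(r)}z^{-r}$ of $T_E(z)$. The entries of the $T^{(r)}$ generate $B$. Filter $B$ by giving them degree $r$. The Yang--Baxter equation reads
$$R(z-w)T_1(z)T_2(w)=T_2(w)T_1(z)R(z-w),\qquad R=(\rho\otimes\rho)\R.$$
Every term of $R(z-w)-1$ has negative total degree in $z,w$. Comparing coefficients of $z^{-r}w^{-s}$ shows that $[T_1^{(r)},T_2^{(s)}]$ has degree less than $r+s$. Hence the associated graded algebra is commutative and finitely generated.
\end{proof}

\subsection{Type $A$}\label{sub-A}
The center $Z$ of $\Y(n)$ is freely generated by the coefficients of the quantum determinant. The algebra $\Y(\ssl_n)$ is a Hopf subalgebra, and $\Y(n)=Z\otimes\Y(\ssl_n)$ \cite[Chapter 1]{M2}. The matrix $T(u)$ is the product of a series in $1+u^{-1}Z[[u^{-1}]]$ with $T_E(u)$, for an $n$-dimensional irreducible module $E$ \cite{W}. The algebra $W(p^n)$ is the quotient of $\Y(n)$ by the coefficients of $u^{-r}$, $r>p$, in $T(u)$ \cite{BK1}.

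\section{Gelfand--Tsetlin supports}

A character of $\Gamma$ with values in a field $k$ is a tuple $\gamma=(\gamma_i(z))$ of series in $1+z^{-1}k[[z^{-1}]]$. These tuples form a group $\G(k)$ under multiplication. For $c\in\G(\C)$ put $c^u(z)=c(z-u)\in\G(K)$. For $b\in k$ put
$$\alpha_{i,b}=\Big(\frac{z-b+b_{ij}}{z-b-b_{ij}}\Big)_j\in\G(k).$$

\begin{definition}
The \emph{support} $\supp M$ of a $\Y_k$-module $M$ consists of all characters $\gamma$, with values in extensions of $k$, which vanish on $\Gamma_k\cap\Ann M$. Its \emph{dimension} is the supremum of the transcendence degrees of the fields $k(\gamma)$ over $k$. The empty support has dimension $-\infty$.
\end{definition}

The support of a finite dimensional $\Y$-module is its set of \emph{$\ell$-weights}, the joint eigenvalues of $\Gamma$. Their components are rational functions. An $\ell$-weight $c$ in the $\g$-weight space $\mu$ satisfies $c_i(z)=1+(\mu,\alpha_i)z^{-1}+\cdots$.

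For $\ell$-weights, the link between poles and the action of $x^\pm_{i,r}$ is well known, see \cite{Yo}. It extends to arbitrary supports.

\begin{lemma}\label{lem-pole}
Let $M$ be a $\Y_k$-module, let $\gamma\in\supp M$ take values in $k'$, and let $b\in k'$. If neither $\gamma\alpha_{i,b}$ nor $\gamma\alpha_{i,b}^{-1}$ lies in $\supp M$, then $\gamma_i(z)$ is a rational function over $k(\gamma)$ with no pole at $b$.
\end{lemma}

\begin{proof}
Choose $F^\pm\in\Gamma_k\cap\Ann M$ with $F^\pm(\gamma\alpha_{i,b}^{\pm1})\neq0$. Define $F^\pm_m\in\Gamma_k$ by the identity $F^\pm(\eta\,\alpha_{i,x}^{\pm1})=\sum_mF_m^\pm(\eta)x^m$ in $\eta$ and $x$. By \eqref{eq-he},
$$\sum_mx^\pm_{i,r+m}F_m^\pm=F^\pm x^\pm_{i,r}\in\Ann M.$$
Since $\Gamma_k$ is commutative, \eqref{eq-ef} gives, for every $r\geq0$,
$$\sum_{m,l}\xi_{i,r+m+l}F^+_mF^-_l=\sum_{m,l}[x^+_{i,r+m},x^-_{i,l}]F^+_mF^-_l\in\Ann M.$$
Evaluate at $\gamma$ and put $h(x)=\sum_{m,l}F^+_m(\gamma)F^-_l(\gamma)x^{m+l}$. The result says that $h(z)\gamma_i(z)$ is a polynomial. Finally $h(b)\neq0$.
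\end{proof}

In the rest of this section and in Section \ref{sec-poly}, $V$ is an irreducible $\Y$-module with annihilator $I\neq0$, and $A=\Y/I$. As $V$ has at most countable dimension, $\End_\Y V=\C$. By the density theorem $V_K$ is irreducible.

By Proposition \ref{prop-growth} the dimension $\delta$ of $\supp V$ is finite. The support of $V_K$ has dimension $\delta$ as well. Call $\gamma\in\supp V_K$ \emph{generic} if $K(\gamma)$ has transcendence degree $\delta$ over $K$. In that case $\C(\gamma)$ has transcendence degree $\delta$ over $\C$, and $u$ is transcendental over $\C(\gamma)$.

\begin{lemma}\label{lem-shift}
Let $\gamma$ be generic. If $c\in\G(\C)$ and $c\neq1$, then $\gamma c^u\notin\supp V$. Moreover, each $\gamma_i(z)$ is a rational function over $\C(\gamma)$.
\end{lemma}

\begin{proof}
Put $k=\C(\gamma)$. Let $p_\nu\in k$ be the coefficients of the series $\log\gamma_i$, and let $h_\nu(u)\in\C[u]$ be the corresponding coefficients of the $\log c_i^u$. Since $c\neq1$, the degrees of the $h_\nu$ are unbounded.

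Suppose $\gamma c^u\in\supp V$. Then the elements $p_\nu+h_\nu(u)$ generate a field of transcendence degree at most $\delta$, while $k(u)$ has transcendence degree $\delta+1$. So a nonzero $\C$-derivation $\partial$ of $k(u)$ kills all of them:
$$\partial p_\nu=-h_\nu'(u)\,\partial u.$$
Here $\partial u\neq0$, since otherwise $\partial=0$. The left hand sides span a $k$-space of dimension at most $\dim_k\Omega_{k/\C}=\delta$. The right hand sides span an infinite dimensional $k$-space. This is a contradiction.

For the last assertion take $c=\alpha_{i,0}^{\pm1}$ and apply Lemma \ref{lem-pole} to $V$ with $b=u$.
\end{proof}

\subsection{Supports of tensor products}
Let $E$ be finite dimensional. Choose a basis $e_1,\dots,e_s$ of weight vectors of non-decreasing height such that $\Gamma$ preserves each $E^j=\langle e_1,\dots,e_j\rangle$. Let $c[j]$ be the $\ell$-weight of $E^j/E^{j-1}$.

By \eqref{eq-tri}, the subspaces $E^j\otimes M$ of $E_u\otimes M$ are $\Gamma$-stable. On the $j$-th quotient $\xi_i(z)$ acts as $c[j]^u_i(z)\,\xi_i(z)$. The same holds for $M\otimes E_u$ with the heights in the opposite order. Hence
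\begin{equation}\label{eq-supp}
\supp(E_u\otimes M),\ \supp(M\otimes E_u)\subset\bigcup_jc[j]^u\supp M.
\end{equation}

Now let $E$ be irreducible and nontrivial. Then $e_1$ spans the lowest weight space and $e_s$ spans the highest. In particular $c[1]$ and $c[s]$ each occur only once in the list. Let $\mathfrak i_j\subset\Gamma_K$ be the translate of $\Gamma_K\cap I_K$ by $c[j]^u$. Its zero set is $c[j]^u\supp V_K$. Put
$$\fb_-=\mathfrak i_2\cdots\mathfrak i_s,\qquad\fb_+=\mathfrak i_1\cdots\mathfrak i_{s-1}.$$
Let $w\in G$ represent the longest element of the Weyl group.

\begin{lemma}\label{lem-rank}
For every $A_K$-module $M$ we have, in $E_u\otimes M$,
$$\fb_-(E\otimes M)\subset e_1\otimes M,\qquad w(\fb_+)(e_j\otimes M)=0\quad(j>1).$$
Neither $\fb_-$ nor $\fb_+$ annihilates $E_u\otimes V_K$.
\end{lemma}

\begin{proof}
The ideal $\mathfrak i_j$ maps $E^j\otimes M$ into $E^{j-1}\otimes M$. This gives the first inclusion. For $M=A_K$ it shows that the matrices in $\Delta_u(\fb_+)$ vanish modulo $I_K$ outside the last column. The map $\Delta_u$ is $G$-equivariant, and $w$ permutes the weight spaces of $E$, taking the highest to the lowest. So the matrices in $\Delta_u(w(\fb_+))$ vanish modulo $I_K$ outside the first column.

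Let $\gamma$ be generic. If $\fb_-$ annihilated $e_1\otimes V_K$, it would vanish at $\gamma c[1]^u$. Then $\gamma c[1]^u\in c[j]^u\supp V_K$ for some $j>1$, contrary to Lemma \ref{lem-shift}. For $\fb_+$ use the quotient $(E/E^{s-1})\otimes V_K$.
\end{proof}

\begin{definition}
A set $S$ of $\ell$-weights of $E$ is \emph{closed} if, whenever $c\in S$ and $b$ is a pole of $c_i(z)$, at least one of $c\,\alpha_{i,b}^{\pm1}$ lies in $S$.
\end{definition}

\begin{lemma}\label{lem-closed}
There is a nontrivial finite dimensional irreducible module $E^0$ for which every nonempty closed set contains the highest and the lowest $\ell$-weight.
\end{lemma}

In type $A$ one can take the vector representation. The proof for all types is given in Section \ref{sec-proofs}.

\begin{proposition}\label{prop-small}
Let $E=E^0$. If a $\Y_K$-module $Q$ is annihilated by $\fb_-$ or by $\fb_+$, then $\supp Q$ has dimension less than $\delta$.
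\end{proposition}

\begin{proof}
We treat $\fb_-$; the other case is the same. We have $\supp Q\subset\bigcup_{j>1}c[j]^u\supp V_K$. If the assertion fails, there is a generic $\gamma$ for which
$$S=\{c[j]\mid j>1,\ \gamma c[j]^u\in\supp Q\}$$
is nonempty. We show that $S$ is closed. Since $c[1]\notin S$, this contradicts Lemma \ref{lem-closed}.

Let $c\in S$ and let $b\in\C$ be a pole of $c_i$. By Lemma \ref{lem-shift}, $\gamma_i$ is rational over $\C(\gamma)$. As $u+b$ is transcendental over this field, $\gamma_ic_i^u$ has a pole at $u+b$. By Lemma \ref{lem-pole}, $\gamma\,(c\,\alpha_{i,b}^{\pm1})^u\in\supp Q$ for one of the signs. This point lies in $c[j]^u\supp V_K$ for some $j>1$. Lemma \ref{lem-shift} forces $c\,\alpha_{i,b}^{\pm1}=c[j]$, and then $c[j]\in S$.
\end{proof}

\section{Polynomiality of $R$-matrices}\label{sec-poly}

In this section we prove Theorem \ref{thm-A}. Let $E$ be finite dimensional, irreducible and nontrivial. Let $B_E\subset\End E\otimes A_K$ be the image of $\Y_K$ under $\Delta_u$.

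\begin{definition}\label{def-adm}
A class of $\Y_K$-modules is \emph{admissible for $E$} if:
\begin{itemize}
\item[(a)] it is closed under subquotients, and under tensoring on either side with $F_u$ for every finite dimensional $\Y$-module $F$;
\item[(b)] it does not contain $V_K$;
\item[(c)] it contains every $B_E$-module annihilated by $\fb_-$ or by $\fb_+$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop-main}
If there is an admissible class for $E$, then $T_{E,V}(u)$ and its inverse are polynomial up to a scalar.
\end{proposition}

\begin{proof}
Call the modules in the class \emph{small}. The space $\widehat V=V((u^{-1}))$ is an $A_K$-module containing $V_K$. By \eqref{eq-int},
$$L=T_E(u)(E\otimes V_K)$$
is a submodule of $E_u\otimes\widehat V$ isomorphic to $V_K\otimes E_u$. Let $E^*$ and ${}^*E$ be the two duals of $E$.

\emph{Step 1: $L$ has no nonzero small quotient.} A nonzero map $V_K\otimes E_u\to Q$ gives by adjunction a nonzero map $V_K\to Q\otimes E^*_u$. The latter is injective. If $Q$ were small, $V_K$ would be small.

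\emph{Step 2: $L=E\otimes M$ for a submodule $M\subset\widehat V$.} Put
$$M_0=\{m\in\widehat V\mid e_1\otimes m\in L\},\qquad M_1=\Y_KM_0.$$
Lemma \ref{lem-rank} gives $\fb_-L\subset e_1\otimes M_0$. So the image of $L$ in $E_u\otimes(\widehat V/M_1)$ is annihilated by $\fb_-$. It is small, and hence zero by Step 1. Thus $L\subset E\otimes M_1$.

By \eqref{eq-conn}, the map which sends $y$ to the $(1,1)$ entry of $\Delta_u(y)$ is a linear bijection of $\Y_K$. Acting on $e_1\otimes M_0$, we see that the first coordinates of the elements of $L$ exhaust $M_1$. Therefore
$$E\otimes M_1=L+\sum_{j>1}e_j\otimes M_1.$$
By Lemma \ref{lem-rank}, $w(\fb_+)$ annihilates $Q=(E_u\otimes M_1)/L$. Annihilators are $G$-stable, so $\fb_+$ annihilates $Q$ too. Hence $Q$ is small.

The projection $E_u\otimes M_1\to Q$ is adjoint to a map $M_1\to{}^*E_u\otimes Q$. Its kernel is $M=\{m\in M_1\mid E\otimes m\subset L\}$. So $M$ is a submodule and $M_1/M$ is small. Now $L/(E\otimes M)\subset E_u\otimes(M_1/M)$ is a small quotient of $L$, and it vanishes by Step 1.

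\emph{Step 3: a common denominator.} By Step 2, $t_{ab}(u)V_K\subset M$ and $\tilde t_{cd}(u)M\subset V_K$. Fix $0\neq v\in V$. There is a nonzero polynomial $q$ such that $q(u)\tilde t_{cd}(u)t_{ab}(u)v\in V[u]$ for all indices. By Lemma \ref{lem-bimod},
$$q(u)\,\tilde t_{cd}(u)\,y\,t_{ab}(u)\,y'v\in V[u]\qquad\text{for all }y,y'\in\Y.$$
Since $V=\Y v$, we get $q(u)\tilde t_{cd}(u)\,y\,t_{ab}(u)\in A[u]$ for all $y\in A$.

\emph{Step 4: separation of the two factors.} Suppose that $\sum_jx_j\otimes x_j'\in A\otimes A$ satisfies $\sum_jx_jyx'_j=0$ for all $y\in A$. We claim that this tensor is zero. Given $v'\in V$, write $\sum_jx_j\otimes x'_jv'=\sum_lz_l\otimes v_l$ with linearly independent $v_l$. Then $\sum_lz_lyv_l=0$ for all $y$. By the density theorem the vectors $yv_l$ can be prescribed arbitrarily, so all $z_l$ vanish. As $v'$ is arbitrary, the claim follows.

Applying the claim to the coefficients of the negative powers of $u$ in Step 3, we obtain
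$$q(u)\,\tilde t_{cd}(u)\otimes t_{ab}(u)\in(A\otimes A)[u].$$
Choose a linear form $\phi$ on $A$ with $\phi(1)=1$. Then $q(u)\phi(\tilde t_{11}(u))\,T_{E,V}(u)$ and $q(u)\phi(t_{11}(u))\,T_{E,V}(u)^{-1}$ are polynomials, and both scalar factors are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Clearly (ii) implies (iii). By Lemma \ref{lem-noeth}, (iii) implies (iv) and (v). Each of these implies (i), since it fails for $\Y$. It remains to deduce (ii) from (i). For the trivial module $E$ we have $T_E=1$.

First take $E=E^0$. By \eqref{eq-supp} and Proposition \ref{prop-small}, the modules whose support has dimension less than $\delta$ form an admissible class. So Proposition \ref{prop-main} applies to $E^0$ and any non-faithful irreducible module.

Now let $E$ be any nontrivial irreducible finite dimensional module. By the case just proved, $T_{E^0,E}(z)$ and $T_{E^0,V}(z)$ are scalar multiples of monic polynomials $N'(z)$ and $N''(z)$. Let their degrees be $p'$ and $p''$. By \eqref{eq-cab}, the image of $T_{E^0}(z)$ over $B_E$ is a multiple, by an element of $K((z^{-1}))$, of
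$$P(z)=N'_{12}(z-u)N''_{13}(z).$$
So $P(z)\in\End E^0\otimes B_E[z]$, and $B_E$ is noetherian by Lemma \ref{lem-noeth}.

We claim that $B_E$ is prime. For $a\in\C$, the matrices $u^{-p''}P(u+a)$ and $(-u)^{-p'}P(a)$ are polynomials in $u^{-1}$. Their constant terms are $N'_{12}(a)$ and $N''_{13}(a)$. As $a$ varies, the entries of these constant terms generate $\End E\otimes A$. Hence every element of the prime ring $\End E\otimes A$ is the constant term of an element of $B_E\cap(\End E\otimes A)[u^{-1}]$. Let $x,y\in B_E$ be nonzero, with leading coefficients $x_0,y_0$ at $u=\infty$. Choose $s_0$ with $x_0s_0y_0\neq0$ and lift it to $s\in B_E$ as above. Then $xsy\neq0$, which proves the claim.

Consider the class of $\Y_K$-modules $M$ with $\GK_K(\Y_K/\Ann M)<\GK A$, where the zero algebra has dimension $-\infty$. It satisfies (a) and (b) of Definition \ref{def-adm}, because passing to matrices does not change the Gelfand--Kirillov dimension. By Lemma \ref{lem-rank}, each of $\fb_\pm$ generates a nonzero ideal of $B_E$. By Goldie's theorem such an ideal contains a regular element. Its quotient therefore has dimension at most $\GK_KB_E-1$ \cite[Proposition 3.15]{KL}. As $\GK_KB_E\leq\GK A<\infty$, condition (c) holds. Proposition \ref{prop-main} now gives (ii).
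\end{proof}

\section{Primitive ideals in type $A$}\label{sec-prim}

We recall three results on $U=U(\gl_{np})$ and $W=W(p^n)$. For $\alpha\in\C^{np}$ let $J(\alpha)\subset U$ be the annihilator of the irreducible module with $\rho$-shifted highest weight $\alpha$.

\begin{itemize}
\item[(1)] (Joseph; see the account in \cite{B}.) The primitive ideals of $U$ correspond bijectively to families $(P_c)_{c\in\C/\Z}$ of semistandard tableaux, with the entries of $P_c$ in $c$ and $np$ boxes in total. For $J(\alpha)$, the tableau $P_c$ is the Robinson--Schensted insertion tableau of the subsequence of $\alpha$ lying in $c$. The associated variety is the closure of the orbit whose Jordan type is the row by row sum of the shapes.
\item[(2)] (Losev \cite{L1}, \cite{L3}.) There is a bijection $P\mapsto P^\dagger$ from the primitive ideals of $W$ onto the primitive ideals of $U$ whose associated variety contains the orbit of type $(p^n)$.
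\item[(3)] (Losev \cite[Theorem 5.1.1]{L2}.) If $\alpha$ is antidominant for the Levi subalgebra $\gl_p^{\oplus n}$, then $J(\alpha)=P^\dagger$, where $P$ is the annihilator of an irreducible highest weight $W$-module. This notion of highest weight module agrees with the one for $\Y(n)$ \cite[Section 5]{BGK}.
\end{itemize}

A partition of $np$ dominates $(p^n)$ exactly when it has at most $n$ parts. So the primitive ideals of $W$ are parametrized by the families in (1) in which every tableau has at most $n$ rows.

\begin{proof}[Proof of Theorem \ref{thm-B}]
Let $V$ be an irreducible $\Y(n)$-module. The center acts by scalars, so $V$ is irreducible over $\Y(\ssl_n)$. Its annihilator is centrally generated if and only if $V$ is faithful over $\Y(\ssl_n)$. If it is not, Theorem \ref{thm-A} and Section \ref{sub-A} give a nonzero $g\in\C((u^{-1}))$ such that $g(u)T(u)$ acts as a polynomial. We may assume $g=u^pf$ with $p\geq1$ and $f\in1+u^{-1}\C[[u^{-1}]]$. Then $f(u)T(u)$ has degree at most $p$ in $u^{-1}$ on $V$. This proves (i).

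Take an irreducible module with highest weight $(\lambda_1(u),\dots,\lambda_n(u))$ such that $\lambda_1/\lambda_2$ is not rational. By (i) its annihilator is generated by a maximal ideal of $Z$. Twisting by $f$ multiplies the quantum determinant by $f(u)f(u-1)\cdots f(u-n+1)$, which can be any series in $1+u^{-1}\C[[u^{-1}]]$. So every maximal ideal of $Z$ occurs. This proves (ii), and also (iii) for centrally generated ideals.

Twists preserve highest weight modules, so it remains to prove (iii) for a primitive ideal $P$ of $W$. Let $(P_c)$ be its family of tableaux, with shapes $\mu_c$. The partition $\sum_c\mu_c$ dominates $(p^n)$. Hence $(p^n)$ is a weight of the tensor product of the irreducible $\gl_n$-modules with highest weights $\mu_c$. Thus there are semistandard tableaux $Q_c$ of shape $\mu_c$ in which each of $1,\dots,n$ occurs $p$ times in total.

By the Robinson--Schensted--Knuth correspondence, $(P_c,Q_c)$ gives a word with insertion tableau $P_c$, divided into $n$ weakly increasing blocks. For each $i$, concatenate the $i$-th blocks of these words. This produces a sequence $\alpha$ made of $n$ blocks of length $p$. It is antidominant for $\gl_p^{\oplus n}$, and $J(\alpha)=P^\dagger$ by (1). By (2) and (3), $P$ is the annihilator of an irreducible highest weight module.
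\end{proof}

\section{Irreducibility of tensor products}

Let $V$ be a non-faithful irreducible $\Y$-module and let $E$ be finite dimensional and irreducible. By Theorem \ref{thm-A}, $T_{E,V}(u)$ has a scalar multiple $N_{E,V}(u)\in\End E\otimes A[u]$ which is a monic polynomial of least degree. Minimality gives $N_{E,V}(a)\neq0$ for all $a\in\C$.

If $h\in\C((u^{-1}))$ and $hN_{E,V}$ is a polynomial, then $h$ is rational and has no poles. So $h\in\C[u]$, and in particular $N_{E,V}$ is unique. Define $\widetilde N_{E,V}$ in the same way from $T_{E,V}^{-1}$. Then
\begin{equation}\label{eq-d}
N_{E,V}(u)\widetilde N_{E,V}(u)=\widetilde N_{E,V}(u)N_{E,V}(u)=d_{E,V}(u)\cdot 1
\end{equation}
for a monic $d_{E,V}\in\C[u]$. All three polynomials depend only on $E$ and $A$. By \eqref{eq-int} we have nonzero homomorphisms
$$N_{E,V}(a):V\otimes E_a\to E_a\otimes V,\qquad\widetilde N_{E,V}(a):E_a\otimes V\to V\otimes E_a.$$

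\begin{proof}[Proof of Theorem \ref{thm-C}]
Write $N=N_{E,V}$. We show that every nonzero submodule $S\subset E_a\otimes V$ contains the image of $N(a)$.

The coefficients of $T_E(u)$ preserve $E\otimes S$. By \eqref{eq-cab}, so do those of the polynomial $N_{E,E}(u-a)_{12}N(u)_{13}$. Since $E\otimes E$ is irreducible, $N_{E,E}(0)$ is a nonzero multiple of the flip $\mathsf P$. Setting $u=a$, we find that $\mathsf P_{12}N(a)_{13}=N(a)_{23}\mathsf P_{12}$ preserves $E\otimes S$. Apply this operator to $e\otimes s$, where $s=\sum_je_j\otimes v_j\in S$. We get
$$N(a)(e\otimes v_j)\in S\qquad\text{for all }e\in E\text{ and all }j.$$
By \eqref{eq-conn} and induction on the filtration, the coordinates $v_j$ of the elements of $S$ span a submodule of $V$. It is nonzero, so it equals $V$. Hence $S$ contains the image of $N(a)$, which is therefore the irreducible socle.

If $d_{E,V}(a)\neq0$, then $N(a)$ is invertible and $E_a\otimes V$ is irreducible. If $d_{E,V}(a)=0$, the socle lies in the kernel of the nonzero map $\widetilde N_{E,V}(a)$, so it is a proper submodule.
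\end{proof}

The next statement is the analogue of Hernandez's binary property \cite{H} for finite dimensional modules.

\begin{corollary}\label{cor-binary}
Let $E_1,\dots,E_l$ be real and let $E_{l+1}=V$ be any non-faithful irreducible module. Then $E_1\otimes\dots\otimes E_{l+1}$ is irreducible if and only if $E_i\otimes E_j$ is irreducible for all $i<j$.
\end{corollary}

\begin{proof}
Suppose the whole product is irreducible. Then so is the product of any two adjacent factors, and by Theorem \ref{thm-C} these can be exchanged. Moving $E_i$ to the right until it is next to $E_j$, we see that $E_i\otimes E_j$ is irreducible.

Conversely, $V'=E_2\otimes\dots\otimes E_{l+1}$ is irreducible by induction. It is not faithful, since $\Y$ acts through matrices over $A$. By \eqref{eq-cab}, the product of the $N_{E_1,E_j}(u)$, $j>1$, is a polynomial multiple of $N_{E_1,V'}(u)$. It is invertible at $u=0$. So $N_{E_1,V'}(0)$ is invertible and $E_1\otimes V'$ is irreducible.
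\end{proof}

\begin{corollary}
Let $V$ be any irreducible $W(p^n)$-module. There is an irreducible highest weight $W(p^n)$-module $L$ such that, for all real $\Y(n)$-modules $E_1,\dots,E_l$, the product $E_1\otimes\dots\otimes E_l\otimes V$ is irreducible if and only if $E_1\otimes\dots\otimes E_l\otimes L$ is.
\end{corollary}

\begin{proof}
Choose $L$ with $\Ann L=\Ann V$ by Theorem \ref{thm-B}. The center acts on both products by scalars, so we may restrict to $\Y(\ssl_n)$. Now apply Theorem \ref{thm-C} and Corollary \ref{cor-binary}.
\end{proof}

\begin{example}
Let $V$ be any irreducible $\gl_n$-module with $\dim V>1$. Let $T(u)$ act on it as $1+u^{-1}\mathsf E$, where $\mathsf E=(E_{ij})$ is the matrix of generators. For the $n$-dimensional module $E$ of Section \ref{sub-A} we have $N_{E,V}(u)=u+\mathsf E$. So $E_a\otimes V$ is reducible exactly when $-a$ is a root of the minimal polynomial of $\mathsf E$ on $\C^n\otimes V$.
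\end{example}

\section{Proofs of Proposition \ref{prop-growth} and Lemma \ref{lem-closed}}\label{sec-proofs}

\subsection{Growth of proper quotients}
We may assume $I\neq\Y$. Filter $\Y$ by $\deg x_{(r)}=2r+1$. The monomials in \eqref{eq-pbw} have degree at most $2(r+s)$. So the associated graded algebra is $S(\g[t])$, and the commutator with $x_{(r)}$ induces the adjoint action of $xt^r$. Hence $\mathfrak J=\operatorname{gr}I$ is a nonzero graded $\g[t]$-stable ideal. It suffices to show that the Hilbert function of $S(\g[t])/\mathfrak J$ is polynomially bounded.

Let $\mathfrak J_m\subset S^m(\g[t])$ be the projection of $\mathfrak J\cap S^{\leq m}(\g[t])$. It is a $\g[t]$-submodule, and we fix $m\geq1$ for which it is nonzero. Identify $S^m(\g[t])$ with $(\g^{\otimes m}[t_1,\dots,t_m])^{S_m}$. This is a finitely generated module over $\Lambda=\C[t_1,\dots,t_m]^{S_m}$. At a point with distinct coordinates its fiber is $\g^{\otimes m}$, on which $\g[t]$ acts through a surjection onto $\g^{\oplus m}$.

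Let $\mathfrak n$ be the positive nilpotent subalgebra, $\mathfrak h$ the Cartan subalgebra and $e$ a highest root vector. The module $\mathfrak J_m$ contains a nonzero vector killed by $\mathfrak n[t]$. By the description of the fibers it has the form $\varphi\,e^{\otimes m}$ with $\varphi\in\Lambda$. On $\Lambda e^{\otimes m}$ the algebra $\mathfrak h[t]$ acts by multiples of the power sums, so $\Lambda\varphi\,e^{\otimes m}\subset\mathfrak J_m$. This subspace generates a $\g[t]$-submodule which is $\Lambda$-stable and surjects onto a general fiber. By Nakayama's lemma, $\psi\,S^m(\g[t])\subset\mathfrak J_m$ for some nonzero $\psi\in\Lambda$.

Order the variables $xt^r$ first by $r$ and then by an order on a basis of $\g$. Order monomials first by length and then lexicographically, starting from the largest variable. Let $t_1^{\nu_1}\cdots t_m^{\nu_m}$ be the lexicographically leading monomial of $\psi$, and put $\nu=\nu_1$. For $s_1>\dots>s_m$, the leading monomial of $\psi\cdot\prod_jx^jt^{s_j}$ is $\prod_jx^jt^{s_j+\nu_j}$. So every monomial $\prod_{j=1}^mx^jt^{r_j}$ with $r_j-r_{j+1}>\nu$ and $r_m\geq\nu$ is a leading monomial of $\mathfrak J$.

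The quotient is spanned by the monomials divisible by none of these. In such a monomial the exponents of $t$ lie in a union of at most $m$ intervals of length $\nu$. Thus it involves at most $D=m(\nu+1)\dim\g$ distinct variables. There are $O(N^{2D})$ such monomials of degree at most $N$. This proves Proposition \ref{prop-growth}. \qed

\subsection{Closed sets of $\ell$-weights}
Let $\varpi$ be a nonzero minuscule weight if there is one. In types $E_8$, $F_4$ and $G_2$ let $\varpi$ be the highest short root, all roots of $E_8$ being counted as short. In each case $\varpi$ is fundamental. Let $E^0$ be a fundamental $\Y$-module of highest $\g$-weight $\varpi$. Its nonzero weights form the Weyl group orbit of $\varpi$ and have multiplicity one. Denote by $c^\mu$ its $\ell$-weight of weight $\mu\neq0$.

Let $S$ be nonempty and closed. Suppose $c^\mu\in S$ and $(\mu,\alpha_i)>0$. Then $c_i^\mu$ is not constant, so it has a pole. The vector $\mu+\alpha_i$ is longer than $\mu$ and is not a weight. Therefore
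\begin{equation}\label{eq-forced}
c^\mu\alpha_{i,b}^{-1}\in S\quad\text{for every pole $b$ of }c^\mu_i.
\end{equation}
The same holds with $\alpha_{i,b}$ in place of its inverse if $(\mu,\alpha_i)<0$. So $S$ contains $c^{s_i\mu}$ whenever $\langle\mu,\alpha_i^\vee\rangle=\pm1$. This proves the lemma in the minuscule case.

In the three remaining types, it shows that if $S$ contains $c^\mu$ for one short root $\mu$, then it does so for all short roots of the same sign. A fundamental module has only one dominant $\ell$-weight; this is proved in \cite{FM} and passes to Yangians by \cite{GTL}. So an $\ell$-weight of weight zero differs from $1$ and has a pole. Hence $S$ contains some $c^\mu$ with $\mu\neq0$.

It remains to exclude that only one sign occurs. The automorphism $\xi_i(z)\mapsto\xi_i(-z)$, $x^\pm_{i,r}\mapsto(-1)^{r+1}x^\mp_{i,r}$ exchanges the signs and preserves closedness. So we may suppose that only positive roots occur.

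Let $\alpha_i$ be a short simple root and put $d=b_{ii}$. If $m=\langle\mu,\alpha_i^\vee\rangle>0$, the vector of weight $\mu$ is killed by all $x^+_{i,r}$. By Drinfeld's classification for $\ssl_2$ \cite{D2}, $c_i^\mu$ is then a product of $m$ factors $(z-a+d)/(z-a)$. In particular
$$c_i^{\alpha_i}=\frac{(z-a+d)(z-b+d)}{(z-a)(z-b)},$$
where we label the roots so that $b$ is a pole. Then $a\neq b+d$. By \eqref{eq-forced}, $c'=c^{\alpha_i}\alpha_{i,b}^{-1}$ lies in $S$, and
$$c'_i=\frac{(z-a+d)(z-b-d)}{(z-a)(z-b)}$$
has a pole at $a$. The weight $-\alpha_i$ does not occur in $S$, so $c'\alpha_{i,a}=c^{\alpha_i}$. This gives $a=b$. Thus $c_i^{\alpha_i}$ has a double pole for every short simple root $\alpha_i$.

In types $E_8$ and $F_4$ take adjacent short simple roots $\alpha_i,\alpha_j$ and put $\mu=\alpha_i+\alpha_j$. Let $y$ be the pole of $c^\mu_i$ and $x$ the pole of $c^\mu_j$. By \eqref{eq-forced}, $c^{\alpha_i}=c^\mu\alpha_{j,x}^{-1}$, so
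$$c_i^{\alpha_i}=\frac{z-y+d}{z-y}\cdot\frac{z-x+d/2}{z-x-d/2}.$$
A double pole requires $y=x+d/2$. By symmetry $x=y+d/2$, which is impossible.

In type $G_2$ let $\alpha_i$ be short and $\alpha_j$ long. After a shift, $c^\varpi_i=(z+d)/z$ and $c_j^\varpi=1$. Two applications of \eqref{eq-forced} give $c^{\alpha_i}=c^\varpi\alpha_{i,0}^{-1}\alpha_{j,3d/2}^{-1}$. Its $i$-th component is $(z-d)/(z-3d)$, which has no double pole. This proves Lemma \ref{lem-closed}. \qed

\begin{thebibliography}{KTWWY}

\bibitem[BS]{BS} R. Biswal, S. J. Sierra, \emph{Ideals in enveloping algebras of affine Kac--Moody algebras}, Algebra Number Theory 19 (2025).

\bibitem[B]{B} J. Brundan, \emph{M\oe glin's theorem and Goldie rank polynomials in Cartan type $A$}, Compos. Math. 147 (2011).

\bibitem[BGK]{BGK} J. Brundan, S. Goodwin, A. Kleshchev, \emph{Highest weight theory for finite $W$-algebras}, Int. Math. Res. Not. (2008).

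\bibitem[BK1]{BK1} J. Brundan, A. Kleshchev, \emph{Shifted Yangians and finite $W$-algebras}, Adv. Math. 200 (2006).

\bibitem[BK2]{BK2} J. Brundan, A. Kleshchev, \emph{Representations of shifted Yangians and finite $W$-algebras}, Mem. Amer. Math. Soc. 196 (2008).

\bibitem[C]{C} I. Cherednik, \emph{A new interpretation of Gelfand--Tzetlin bases}, Duke Math. J. 54 (1987).

\bibitem[D1]{D1} V. Drinfeld, \emph{Hopf algebras and the quantum Yang--Baxter equation}, Soviet Math. Dokl. 32 (1985).

\bibitem[D2]{D2} V. Drinfeld, \emph{A new realization of Yangians and quantized affine algebras}, Soviet Math. Dokl. 36 (1988).

\bibitem[Du]{Du} M. Duflo, \emph{Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple}, Ann. of Math. 105 (1977).

\bibitem[FKPRW]{FKPRW} M. Finkelberg, J. Kamnitzer, K. Pham, L. Rybnikov, A. Weekes, \emph{Comultiplication for shifted Yangians and quantum open Toda lattice}, Adv. Math. 327 (2018).

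\bibitem[FM]{FM} E. Frenkel, E. Mukhin, \emph{Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. 216 (2001).

\bibitem[FLZ]{FLZ} V. Futorny, Z. Li, J. Zhang, \emph{Irreducibility of the tensor product of Yangian $\Y(\gl_{m|n})$ evaluation modules}, arXiv:2607.24334.

\bibitem[FRZ]{FRZ} V. Futorny, L. E. Ramirez, J. Zhang, \emph{Relation modules for finite $W$-algebras and tensor products of highest weight evaluation modules for Yangians of type $A$}, arXiv:1806.03197.

\bibitem[GTL]{GTL} S. Gautam, V. Toledano Laredo, \emph{Yangians, quantum loop algebras, and abelian difference equations}, J. Amer. Math. Soc. 29 (2016).

\bibitem[GTLW]{GTLW} S. Gautam, V. Toledano Laredo, C. Wendlandt, \emph{The meromorphic $R$-matrix of the Yangian}, Progr. Math. 340 (2021).

\bibitem[H]{H} D. Hernandez, \emph{Simple tensor products}, Invent. Math. 181 (2010).

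\bibitem[HZ]{HZ} D. Hernandez, H. Zhang, \emph{Shifted Yangians and polynomial $R$-matrices}, Publ. Res. Inst. Math. Sci. 60 (2024).

\bibitem[KLLPW]{KLLPW} J. Kamnitzer, A. Labelle, A. Leroux-Lapierre, T. Pinet, A. Weekes, \emph{Category $\mathcal O$ for truncated shifted Yangians and the bi-infinite Bott--Samelson variety}, arXiv:2607.04480.

\bibitem[KTWWY]{KTWWY} J. Kamnitzer, P. Tingley, B. Webster, A. Weekes, O. Yacobi, \emph{On category $\mathcal O$ for affine Grassmannian slices and categorified tensor products}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem[KWWY]{KWWY} J. Kamnitzer, B. Webster, A. Weekes, O. Yacobi, \emph{Yangians and quantizations of slices in the affine Grassmannian}, Algebra Number Theory 8 (2014).

\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. 151 (2015).

\bibitem[Kn]{Kn} H. Knight, \emph{Spectra of tensor products of finite dimensional representations of Yangians}, J. Algebra 174 (1995).

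\bibitem[KL]{KL} G. Krause, T. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, Grad. Stud. Math. 22, Amer. Math. Soc., 2000.

\bibitem[Le]{Le} S. Levendorskii, \emph{On PBW bases for Yangians}, Lett. Math. Phys. 27 (1993).

\bibitem[L1]{L1} I. Losev, \emph{Quantized symplectic actions and $W$-algebras}, J. Amer. Math. Soc. 23 (2010).

\bibitem[L2]{L2} I. Losev, \emph{$1$-dimensional representations and parabolic induction for $W$-algebras}, Adv. Math. 226 (2011).

\bibitem[L3]{L3} I. Losev, \emph{Primitive ideals for $W$-algebras in type $A$}, J. Algebra 359 (2012).

\bibitem[Ma]{Ma} W. S. Martindale, \emph{Prime rings satisfying a generalized polynomial identity}, J. Algebra 12 (1969).

\bibitem[M1]{M1} A. Molev, \emph{Irreducibility criterion for tensor products of Yangian evaluation modules}, Duke Math. J. 112 (2002).

\bibitem[M2]{M2} A. Molev, \emph{Yangians and classical Lie algebras}, Math. Surveys Monogr. 143, Amer. Math. Soc., 2007.

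\bibitem[RS]{RS} E. Ragoucy, P. Sorba, \emph{Yangian realisations from finite $W$-algebras}, Comm. Math. Phys. 203 (1999).

\bibitem[W]{W} C. Wendlandt, \emph{The $R$-matrix presentation for the Yangian of a simple Lie algebra}, Comm. Math. Phys. 363 (2018).

\bibitem[Yo]{Yo} C. Young, \emph{Quantum loop algebras and $\ell$-root operators}, Transform. Groups 20 (2015).

\end{thebibliography}

\end{document}
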